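# An Almost Single-Exponential Algorithm for Pathwidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that, for an $n$-vertex graph and an integer $k$, finds a path decomposition of width at most $k$ or reports that none exists, in time $2^{O(k\log^2k)}\cdot n^{O(1)}$. The best published dependence on $k$ is $2^{O(k^2)}$ and rests on the typical sequences of Bodlaender and Kloks. Our algorithm instead cuts the unknown decomposition at a narrow bag and recurses on both sides. Its running time follows from a counting lemma, which shows that few of the possible cuts have to be pursued.

## 1 Introduction

Pathwidth owes its name to Robertson and Seymour [21], but it has been studied under other names as well. It equals the vertex separation number [13], and it is one less than the node search number and the interval thickness [14]. It also lies between treewidth and treedepth: $\mathbf{tw}(G)\le\mathbf{pw}(G)\le\mathbf{td}(G)-1$.

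The Pathwidth problem asks whether $\mathbf{pw}(G)\le k$ for a given graph $G$ and integer $k$. It is NP-complete [3], even on chordal graphs [11], and solvable in linear time on trees [9]. Anand [2] recently gave an $O(\log n)$-approximation, and Bonnet [7] showed that approximation within any constant factor is NP-hard.

All three width measures are fixed-parameter tractable. For treewidth and pathwidth, explicit dynamic programs were found in 1991 by Bodlaender and Kloks [6] and by Lagergren and Arnborg [16], and Bodlaender [5] reached time $2^{O(k^3)}\cdot n$. Reidl, Rossmanith, Sánchez Villaamil and Sikdar [20] decided treedepth in time $2^{O(k^2)}\cdot n$ and noted that this exponent was smaller than the one known for treewidth. Fürer [10], building on [6], obtained $2^{O(k^2)}\cdot n$ for pathwidth, and Korhonen and Lokshtanov [15] obtained $2^{O(k^2)}\cdot n^4$ for treewidth. As far as we know, these are the best published dependences on $k$.

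For treedepth and pathwidth the square has the same cause: a table entry spends about $k$ bits on each of about $k$ vertices of a bag. This raises the following question.

**Problem.** *Can pathwidth be computed with an exponent that is close to linear in $k$?*

We show that it can. We prove two results.

- Given a path decomposition of width $k+1$ and optimal solutions for certain subgraphs, Pathwidth can be solved in time $2^{O(k\log^2k)}\cdot n^{O(1)}$, even with prescribed first and last bags (Theorem 1).
- The same running time is possible when only the graph is given (Theorem 2).

The polynomial in $n$ is not linear, and we have not optimized it.

We view a path decomposition as a chain of separations. A subproblem consists of two separations $x,y$ of orders $|x|\ge|y|$, which must be joined using bags of size at most $q$. We cut it at a separation of some order $\ell$ and measure progress by $2q-|x|-|y|$. There are $k^{O(\ell-|y|)}$ candidates for the cut. In the half that contains $x$ the measure drops by $\ell-|y|$, which pays for them. In the other half it drops only by $f=\ell-|x|$. The counting lemma (Lemma 11) shows that this half has to be tried for only $k^{O(f\log k)}$ candidates.

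Several ingredients are borrowed. The uncrossing in Lemma 1 goes back to Bienstock and Seymour [4] and to Tamaki's commitment lemma [22]. Branching so that a minimum cut grows comes from important separators [8, 17]. Chains of minimum cuts are used in treewidth reduction [18] and in flow-augmentation [12]. Splitting at safe separators under a flow-based measure is central to [15]. The halving step in Lemma 11 adapts the usual way of deriving Erdős–Hajnal bounds from large homogeneous pairs [1].

## 2 Preliminaries

Graphs are finite and simple, and we assume $k\ge2$. We write $N(D)$ and $N[D]$ for the open and closed neighborhoods of a vertex set $D$.

A *path decomposition* is a sequence of vertex sets, called *bags*, such that every vertex occurs in a nonempty interval of bags and every edge lies in a bag. Its *width* is the largest bag size minus one. The *pathwidth* $\mathbf{pw}(G)$ is the least width of a path decomposition of $G$.

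### 2.1 States and Sweeps

**Definition 1 (State).** A *state* of a graph $H$ is a map $a\colon V(H)\to\{0,1,2\}$ such that no edge joins a vertex of value $0$ to one of value $2$. It *misses* the vertices of value $0$, *touches* all others, and *holds* those of value $1$. Its *order* $|a|$ is the number of held vertices.

States form a distributive lattice under pointwise minimum $\wedge$ and maximum $\vee$, and
$$|a\wedge b|+|a\vee b|=|a|+|b|.\tag{1}$$
We write $a{\uparrow}v$ for the least state above $a$ with a larger value at $v$, and $a{\downarrow}v$ for the greatest state below $a$ with a smaller value at $v$.

For $a\le b$, the interval $[a,b]$ consists of the states between $a$ and $b$. We put $\Delta(a,b)=\{v: a(v)<b(v)\}$ and $\operatorname{len}(a,b)=\sum_v(b(v)-a(v))$.

**Definition 2 (Sweep).** A *sweep* from $a$ to $b$ is a sequence of states from $a$ to $b$ in which each *move* raises one value by one. Its *peak* is the largest order of its states. The least peak of such a sweep is $\operatorname{pk}(a,b)$.

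We tacitly delete repeated states. The held sets of a sweep from the constant state $0$ to the constant state $2$ form a path decomposition. Conversely, a path decomposition gives a sweep by introducing and forgetting vertices one at a time. Hence $\mathbf{pw}(H)+1=\operatorname{pk}(0,2)$.

The map $a\mapsto2-a$ preserves orders and reverses sweeps, so every statement and procedure below has a *backward* version.

A map between $a$ and $b$ is a state exactly when its restriction to $\Delta(a,b)$ is a state of $H[\Delta(a,b)]$. The components of that graph can therefore be raised independently. Two pairs are *copies* if they have the same set $\Delta$ and the same values on it. Copies have the same values of $\operatorname{pk}(a,b)-|a|$ and $\operatorname{pk}(a,b)-|b|$. For example, $(a,a\vee b)$ is a copy of $(a\wedge b,b)$.

To *clamp* a state $P$ to $[a,b]$ means to replace it by $(P\vee a)\wedge b$.

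### 2.2 Thin States and Closed States

Let $\mu(a,b)$ be the least order in $[a,b]$, and call the states of this order *thin* in $[a,b]$. By (1) they form a sublattice.

Consider the subgraph induced by $\{v:a(v)\le1\le b(v)\}$. The held sets of the states in $[a,b]$ are exactly its vertex separators between the held set of $a$ and the held set of $b$. By Menger's theorem, these two sets are joined by $\mu(a,b)$ disjoint paths, and every state in $[a,b]$ holds a vertex of each path.

Maximum flow computations give, in polynomial time, the least and greatest thin states and a maximal chain $C_0<\dots<C_N$ of thin states. We call the pairs $(C_{i-1},C_i)$ its *windows*. Each $\Delta(C_{i-1},C_i)$ is connected, since otherwise raising one component would give another thin state. For every thin state $B$, maximality of the chain gives $(B\wedge C_i)\vee C_{i-1}\in\{C_{i-1},C_i\}$. Consequently:

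$(\ast)$ Either $B\wedge C_{i-1}=B\wedge C_i$, or $(B\wedge C_{i-1},B\wedge C_i)$ is a copy of the $i$-th window.

**Lemma 1.** *Let $a\le m\le b$.*

1. *If $m$ is thin in $[a,m]$, then $\operatorname{pk}(m,b)\le\operatorname{pk}(a,b)$. If $m$ is thin in $[m,b]$, then $\operatorname{pk}(a,m)\le\operatorname{pk}(a,b)$.*
2. *If $a$ is thin in $[a,b]$ and $z\ge a$, then $\operatorname{pk}(z,z\vee b)-|z|\le\operatorname{pk}(a,b)-|a|$ and $|z\vee b|-|z|\le|b|-|a|$.*

*Proof.* Let $P$ run through an optimal sweep from $a$ to $b$. For the first claim, $|P\vee m|=|P|+|m|-|P\wedge m|\le|P|$. The second claim is its backward version. For part 2, $|z\vee P|=|z|+|P|-|z\wedge P|\le|z|+|P|-|a|$. ∎

**Definition 3 (Closed state).** Let $e\ge0$. A state $z\le h$ is *$e$-closed below $h$* if no state $z'$ with $z<z'\le h$ has $|z'|\le|z|$ and $\operatorname{pk}(z,z')\le|z|+e$.

**Lemma 2.** *Let $a\le b$, and let "closed" mean $e$-closed below some $h\ge b$.*

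1. *If $a$ and $b$ are thin in $[a,b]$ and $\operatorname{pk}(a,b)\le|a|+e$, then every closed $z\ge a$ satisfies $z\ge b$.*
2. *Suppose $|a|<|b|$ and $\operatorname{pk}(a,b)\le|b|+e$. Then there are $a'\in[a,b]$ and $v\in\Delta(a,b)$, with $|a'|=|b|-1$ and $\operatorname{pk}(a',b)\le|b|+e$, such that every closed $z\ge a'$ touching $v$ satisfies $z\ge b$.*
3. *Suppose $|b|<|a|$ and $\operatorname{pk}(a,b)\le|a|+e$. Then there is $b'\in[a,b]$, with $|b'|<|a|$ and $\operatorname{pk}(a,b')\le|a|+e$, such that every closed $z\ge a$ satisfies $z\ge b'$.*

*Proof.* Part 1 follows from Lemma 1(2).

For part 2, choose $a'\in[a,b]$ maximal subject to $|a'|<|b|$ and $\operatorname{pk}(a',b)\le|b|+e$. Let $a''$ follow $a'$ in an optimal sweep to $b$. By Lemma 1(1) and maximality, $\mu(a'',b)\ge|b|$. So $|a''|=|b|=|a'|+1$, and the move from $a'$ to $a''$ raises a vertex $v$ from $0$ to $1$. Now apply part 1 to $(a'',b)$.

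For part 3, choose $b'$ minimal in the same way and let $b''$ precede it. Part 1 gives $z\ge b''$. The move from $b''$ to $b'$ raises a vertex from $1$ to $2$. If $z\vee b'\ne z$, the same move lowers the order of $z$, so $z$ is not closed. ∎

## 3 Guides

In Sections 3 and 4, the graph $G$ comes with a path decomposition $X_0,\dots,X_r$ of width at most $k+1$, where $X_0=X_r=\emptyset$ and $r=O(n)$. Put $K=3(k+2)$. A number or a set is *small* if it, or its size, is bounded by a fixed polynomial in $K$.

A *block* is a component $D$ of some $G-(X_i\cup X_j)$. It lies *between* $i$ and $j$ if its vertices occur only in $X_{i+1},\dots,X_{j-1}$. The *table* of $D$ contains, for all $I,O\subseteq N(D)$, an optimal sweep of $G[N[D]]$ from $1_I$ to $2-1_O$, where $1_I$ denotes the indicator of $I$. These peaks are at most $K$, because we may hold $N(D)$ throughout and follow the given decomposition.

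The block $D$ is *$s$-good* if there are $I,O\subseteq N(D)$ of equal size, joined by $|I|$ disjoint paths in $G[N[D]]$, for which the peak is at most $|I|+s$. It is *$s$-narrow* if $I=O=N(D)$ is such a choice, that is, if $\mathbf{pw}(G[D])<s$.

We work with the states of a *host* $H$, which is of one of two kinds:

- $H=G$, and the tables of all blocks are known. The *border* of $H$ is empty.
- $H=G[N[D_0]]$ for a block $D_0$, and the tables of all smaller blocks are known. The *border* consists of $N(D_0)$ and one vertex of $D_0$.

A block $D$ that meets $H$ and avoids the border has a known table and satisfies $N[D]\subseteq V(H)$.

For the rest of this section, fix states $x\le y$ of order at most $K$ and put $U=\Delta(x,y)$. A guide sweeps almost all of $U$ and holds few vertices apart from one on each of some paths.

**Definition 4 (Guide).** A *guide of rank $s$* consists of

- a small set $M$ containing all vertices held by $x$ or $y$,
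- a small family of disjoint paths in $H'=H[U\setminus M]$, and
- a sweep of $H'$ from $0$ to $2$ of peak at most $K$.

A path is *active* in a state that holds one of its vertices. We require that the order of each state of the sweep is at most $s$ plus the number of its active paths.

Each path is active during an interval of the sweep, so the set of active paths changes a small number of times. Suppose two states $P\le P'$ of the guide have the same active paths. Every $Q\in[P,P']$ has a value at least $1$ and a value at most $1$ on each of these paths, and therefore holds a vertex of each. Thus
$$|Q|\ge|P|-s.\tag{2}$$

**Definition 5 (Witness).** A *witness of rank $s$* is a small set $W$, with $x=0$ and $y=2$ on $W$, that has the following property. If $a\le b$ lie in $[x,y]$, $a\le1\le b$ on $W$, and $\operatorname{pk}(a,b)\le K$, then $\operatorname{pk}(a,b)>\mu(a,b)+s$.

**Lemma 3.** *For $0\le s\le K$, a guide or a witness of rank $s$ can be found in time $2^{O(k)}n^{O(1)}$. For $s=K$ the result is a guide.*

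*Proof.* Let $J$ consist of $0$, $r$, and the index of one bag for each border vertex and each vertex held by $x$ or $y$. We select indices from left to right, starting with $0$. If $i$ was selected last, let $j>i$ be least such that one of the following holds:

- some block between $i$ and $j$ meets $U$ and is not $s$-good;
- $j\in J$.

In the first case, record such a block and select $j-1$ and $j$. Otherwise select $j$. The blocks considered here avoid the bags indexed by $J$, so their tables are known and $x=0$, $y=2$ on them. The recorded blocks are disjoint.

Suppose that $2K+1$ blocks are recorded. We claim that one vertex from each forms a witness. Let $a,b$ violate Definition 5. Some recorded block $D$ avoids the held sets of $a$ and $b$, so $a=0$ and $b=2$ on $D$. Take the $\mu(a,b)$ paths from Section 2.2 and consider their maximal subpaths in $N[D]$. The first vertices of these subpaths form a set $I\subseteq N(D)$, and the last vertices form a set $O\subseteq N(D)$.

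Restrict a state $P\in[a,b]$ to $N[D]$ and clamp it to $[1_I,2-1_O]$. The newly held vertices are the first vertices of value $0$ and the last vertices of value $2$. Consider a path with $p\ge1$ subpaths, on which $P$ holds $\eta$ vertices.

- A newly held vertex at the start of the first subpath forces $P$ to hold an earlier vertex of the path. The end of the last subpath is symmetric.
- A gap between two subpaths has at most one newly held vertex at its ends, unless $P$ holds a vertex in the gap.

So the clamped state holds at most $p+\eta-1$ vertices of this path. The bound also holds for $p=0$, since $\eta\ge1$. In total, the clamped state has order at most $|I|+|P|-\mu(a,b)$.

Clamping an optimal sweep from $a$ to $b$ therefore gives peak at most $|I|+s$. Its first state has no value $2$ and its last state has no value $0$, so it extends to a sweep from $1_I$ to $2-1_O$ with the same peak. Hence $D$ is $s$-good, a contradiction.

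Now suppose that at most $2K$ blocks are recorded. Let $M$ be the set of vertices of $H$ in the selected bags. Then $|M|=O(K^2)$, and every component of $H[U\setminus M]$ is an $s$-good block.

If at least $3K+|M|+1$ of these components are not $s$-narrow, take one vertex from each of that many. This is a witness. Indeed, for a violating pair $a,b$, deleting $M$ cuts the $\mu(a,b)$ paths into at most $K+|M|$ pieces. So some chosen component avoids the paths and both held sets. An optimal sweep from $a$ to $b$ raises it from $0$ to $2$ while holding at most $s$ of its vertices, so it is $s$-narrow, a contradiction.

Otherwise, take the sweep and paths that show each component to be $s$-narrow, or else $s$-good. Restrict them to the component and concatenate the sweeps. A narrow component contributes no path, and any other contributes $O(K)$ subpaths. A path that loses all its held vertices in the restriction also lowers the order by at least one. So we obtain a guide. For $s=K$ all blocks are narrow, and this last case applies. ∎

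We now fix a guide of rank $s$. It lets us move cheaply between states that agree on a small set.

**Lemma 4.** *For $c\in[x,y]$ with $|c|\le K$, one can compute in polynomial time a small set $\operatorname{Marks}(c)$ with the following property. Let $b\in[x,y]$ agree with $c$ on $\operatorname{Marks}(c)$. If $b\ge c$, then $\operatorname{pk}(c,b)\le|b|+s$. If $b\le c$, then $\operatorname{pk}(b,c)\le|b|+s$.*

*Proof.* Call a move of the guide an *event* if it changes the set of active paths or the value of a vertex held by $c$. Let $\operatorname{Marks}(c)$ consist of $M$, the held set of $c$, and the held sets of the guide just before and just after each event. By symmetry assume $b\ge c$. Then $c=0$ on $\Delta(c,b)$.

Let $D$ be a component of $H[\Delta(c,b)]$. Consider the part of the guide from the last state that is $0$ on $D$ to the first state $P'$ that is $2$ on $D$. Every state strictly inside this part holds a vertex of $D$, so the part contains no event. In particular, a neighbor of $D$ in $H'$ that is held by $c$ has a constant value there, and this value must be $1$.

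Let $P$ be a state of this part, and obtain $Q$ by raising $P$ to $P\vee b$ on $D$. If $v\in D$ and $b(v)=2$, then all neighbors of $v$ outside $D$ are held by $c$. Hence $Q$ is a state in $[P,P']$. By (1) and (2), $P\wedge b$ holds at most $s$ more vertices of $D$ than $b$ does. Raising the components one after another along the states $P\wedge b$ gives the required sweep. ∎

A *bump* is a pair $Z<Z^+$ in $[x,y]$ such that $|Z|\le|Z^+|$ and $\Delta(Z,Z^+)$ is connected. It is *easy* if $\Delta(Z,Z^+)$ avoids $M$ and clamping the guide or its backward version gives a sweep from $Z$ to $Z^+$ of peak at most $|Z^+|+s$. Otherwise it is *hard*. This can be tested in polynomial time.

**Lemma 5.** *Let $(Z_i,Z_i^+)$, $1\le i\le N$, be bumps with $|Z_i|\le K$, such that $Z_i\le Z_{i+1}$ and $Z_{i+1}$ is thin in $[Z_i,Z_{i+1}]$. Suppose that every vertex lies in at most two of the sets $E_i=\Delta(Z_i,Z_i^+)$. Then the number of hard bumps among them is small.*

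*Proof.* At most $2|M|$ of the sets $E_i$ meet $M$, and we ignore these. For every other hard bump, the guide holds a vertex of $E_i$ during an interval. Each state of the guide lies in at most $2K$ of these intervals. Losing only a small factor and a small additive term, we may pass to a subfamily in which

- the intervals are disjoint,
- the same paths are active throughout all of them, and
- all $Z_i$ agree on $M$.

By the Erdős–Szekeres theorem, and after reversing the guide if necessary, we may also assume that the intervals occur in the order of their indices. This costs a square root. It remains to bound the size of such a subfamily.

Restrict all states to $H'$. The thinness assumption persists over the relevant range of indices, since the $Z_i$ agree outside $H'$ there. Put
$$\alpha(P,Z)=|P\vee Z|-|P|=|Z|-|P\wedge Z|.$$
For every state $P$,
$$\alpha(P,Z_{i+1})-\alpha(P,Z_i)=|Z_{i+1}|-|Z_i\vee(P\wedge Z_{i+1})|\le0.\tag{3}$$
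Since bump $i$ is hard, its interval contains a state $P_i$ with
$$s<|(P_i\vee Z_i)\wedge Z_i^+|-|Z_i^+|=\alpha(P_i,Z_i)-\alpha(P_i,Z_i^+).$$
Let $i<j$ be in the subfamily. Applying (2) to $Q=P_i\vee(P_j\wedge Z_i^+)$ gives
$$-s\le|Q|-|P_i|=\alpha(P_i,Z_i^+)-\alpha(P_j,Z_i^+).$$
Adding the last two inequalities yields $\alpha(P_j,Z_i^+)<\alpha(P_i,Z_i)$. As $P_j=2$ on $E_i$, the left side equals $\alpha(P_j,Z_i)$, which is at least $\alpha(P_j,Z_j)$ by (3).

The integers $\alpha(P_i,Z_i)\in[-K,K]$ thus decrease strictly, and the subfamily has at most $2K+1$ members. ∎

## 4 Branching Algorithm

### 4.1 Main Algorithm

A pair $x<y$ is *prime* if $|y|\le|x|$ and every state strictly between them has order greater than $|y|$. For example, windows are prime.

Our main procedure receives a prime pair and a budget $q$ with $|x|\le q\le K$. It either fails or returns a state $z$ such that
$$x<z\le y,\qquad\operatorname{pk}(x,z)\le q,\qquad\text{and}\qquad z=y\ \text{ or }\ |z|<|x|.$$
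It must not fail if $\operatorname{pk}(x,y)\le q$.

The procedure uses two subroutines, both of which work with its current guide. Explore searches for progress that does not increase the order. Candidates lists states at which to cut the instance.

**Algorithm 1: Descend$(x,y,q)$**

1. If $\operatorname{len}(x,y)=1$, return $y$. Otherwise let $s$ be the least rank for which Lemma 3 gives a guide. Let $Y\subseteq U$ consist of
   - the vertices of $U$ in $\operatorname{Marks}(x)\cup\operatorname{Marks}(y)$,
   - the witness of rank $s-1$, if $s>0$, and
   - at most two more vertices, so that $\sum_{w\in Y}(y(w)-x(w))\ge2$.
2. Run Explore$(x,y{\downarrow}w,q)$ for each $w\in Y$. If some result has order below $|x|$, return it.
3. If $|x|>q-s$, fail. Otherwise check whether some result differs from $x$. The first time this happens, replace $x$ by a maximal result and go to Step 1. The second time, return $y$.
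4. For $\ell=|x|+1,\dots,q-s$, put $e=q-\ell$ and $\mathcal Z=\emptyset$. For each $A$ in Candidates$(\ell)$, do the following.
   - (a) Skip $A$ unless it passes these tests, in order, with budget $q$:
     - $x$ is thin in $[x,A]$;
     - backward Explore from $A$ to $x$ returns a state of order below $\ell$;
     - for each $w\in Y$ with $A(w)>x(w)$, backward Explore from $A$ to $x{\uparrow}w$ returns $A$.
   - (b) Skip $A$ if $A\le z$ for some $z\in\mathcal Z$.
   - (c) Starting from $z=A$, repeatedly replace $z$ by Explore$(z,y,|z|+e)$. Stop after a replacement that does not lower the order. If now $z=y$, return $y$. Otherwise add $z$ to $\mathcal Z$.
5. Fail.

**Algorithm 2: Explore$(z,h,q)$**

Traverse a search tree whose nodes are states $h'\in[z,h]$, with root $h$. At the node $h'$, let $C$ be the least thin state of $[z,h']$.

1. If $|C|<|z|$, call Descend$(z,C,q)$. If it succeeds, stop and return its result. Otherwise create a child for each $v\in\operatorname{Marks}(C)$ with $z(v)<C(v)$. This child is the greatest state below $h'$ whose value at $v$ is less than $C(v)$.
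2. If $|C|=|z|$, take a maximal chain $z=C_0<\dots<C_N$ of thin states and call Descend with budget $q$ on each window. Starting from $t=z$, go through the windows in order. Whenever the call succeeded and the window has a copy $(t,t')$, replace $t$ by $t'$. Record the final $t$.

At the end, return a maximal recorded state, or $z$ if none was recorded.

**Algorithm 3: Candidates$(\ell)$**

For all $w,w'\in Y$, traverse a search tree of intervals with root $[x{\uparrow}w,y{\downarrow}w']$. Discard empty intervals and those with $\mu>\ell$.

At a node, take a maximal chain $C_0<\dots<C_N$ of thin states. Let $T$ be the union of the sets $\operatorname{Marks}(C)$, where $C$ is $C_0$, $C_N$, or an end of a hard window. A *lower* or *upper constraint* bounds the value of one vertex of $T$ from below or above.

1. If $\mu<\ell$, create a child for every pair of one lower and one upper constraint that together increase $\mu$.
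2. If $\mu=\ell$, consider every set of at most $\ell-|x|$ lower constraints. Output the least thin state that satisfies them, if there is one.

By Lemma 5, the set $T$ is small.

For a value of $\ell$ in Step 4 we write
$$f=\ell-|x|,\qquad g=\ell-|y|.$$
Thus $1\le f\le g$ and $e\ge s$.

The *potential* of Descend$(x,y,q)$ is $\Phi=2q-|x|-|y|$. The calls made at a node of Explore$(z,h,q')$ have potential $2q'-|z|-|C|$, and $|C|$ increases strictly from a node to its children. At the root of the search tree, this potential is at most
$$\Phi-1\ \text{ in Step 2},\qquad\Phi-g\ \text{ in Step 4(a)},\qquad\Phi-f\ \text{ in Step 4(c)}.\tag{4}$$
The only exception is Step 2 with $|x|=|y|$. There $x$ is the only thin state, and no call is made. So the recursion terminates.

### 4.2 Correctness of Algorithm 1

We use induction on $\Phi$ and assume that all recursive calls are correct. The proof has four parts.

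1. Explore finds all progress that does not increase the order (Lemma 6).
2. A yes-instance can be cut at a state that cannot be improved locally (Lemma 7).
3. A closed state lies above this cut as soon as it touches $f$ particular vertices (Lemma 8).
4. This cut is among the candidates (Lemma 9).

**Lemma 6.** *Let $z'$ be the result of* Explore$(z,h,q)$, *and let $\mathcal R$ be the set of states $t\in[z,h]$ with $\operatorname{pk}(z,t)\le q$ and $|t|\le\min(|z|,q-s)$. Then $\operatorname{pk}(z,z')\le q$ and $|z'|\le|z|$. If $|z'|=|z|$, then $z'$ is thin in $[z,z']$, and every $t\in\mathcal R$ satisfies $|t|=|z|$ and $t\le z'$.*

*Proof.* Call $t$ *reachable* if $\operatorname{pk}(z,t)\le q$. Consider first a node with $|C|=|z|$. By Lemma 1(2), its reachable thin states have a greatest element $t^*$.

We claim that the algorithm has $t=t^*\wedge C_i$ after window $i$. Its state is reachable, thin and at most $C_i$, so it is at most $t^*\wedge C_i$. Conversely, if $t^*\wedge C_i\ne t^*\wedge C_{i-1}$, then by $(\ast)$ this pair is a copy of the window. Its peak is at most $q$ by Lemma 1(1), so the algorithm takes this step. Thus $t^*$ is recorded.

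This proves all assertions except the one about $\mathcal R$. Suppose that $\mathcal R\ne\emptyset$ and that no call in the first case of Explore succeeds. Choose $t\in\mathcal R$ of least order. If $|t|=|z|$, then by Lemma 1(1) the state $z$ is thin in $[z,t']$ for all $t'\in\mathcal R$. In that case $\mathcal R$ is closed under joins by Lemma 1(2), and we let $t$ be its greatest element.

Take a deepest node $h'$ with $t\le h'$. Suppose $t\not\ge C$. Then $C\ne z$, so $|C|<|z|$. Also $|t\wedge C|>|C|$, so $|t\vee C|<|t|$. Since no child lies above $t$, the state $t\wedge C$ agrees with $C$ on $\operatorname{Marks}(C)$. Lemma 4, transferred to the copy $(t,t\vee C)$, gives $\operatorname{pk}(t,t\vee C)\le|t|+s\le q$. This contradicts the choice of $t$.

Hence $C\le t$, and $C$ is reachable by Lemma 1(1). If $|C|<|z|$, the call at this node would succeed. So $|C|=|t|=|z|$, and $t$ is recorded. All recorded states lie in $\mathcal R$, so $z'=t$. ∎

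A state of $[x,y]$ *splits* $Y$ if its restriction to $Y$ differs from those of both $x$ and $y$. It is *usable* if it lies on a sweep from $x$ to $y$ of peak at most $q$. Every sweep from $x$ to $y$ contains a splitting state.

Suppose $\operatorname{pk}(x,y)\le q$. Among the usable splitting states of least order, choose a minimal one and call it the *pivot*.

**Lemma 7.** *The pivot $A$ has order at most $q-s$. Moreover, for $b\in[x,y]$:*

1. *if $b<A$, $|b|\le|A|$ and $\operatorname{pk}(b,A)\le q$, then $b$ agrees with $x$ on $Y$;*
2. *if $b>A$, $|b|<|A|$ and $\operatorname{pk}(A,b)\le q$, then $b$ agrees with $y$ on $Y$.*

*Proof.* The bound is clear for $s=0$. Otherwise let $a$ and $a'$ be the first and last splitting states of a sweep of peak at most $q$. Then $a\le1\le a'$ on the witness, so $q\ge\operatorname{pk}(a,a')\ge\mu(a,a')+s$. A thin state of $[a,a']$ splits $Y$ and is usable by Lemma 1(1). Hence $|A|\le\mu(a,a')\le q-s$.

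For part 1, let $m$ be the least thin state of $[b,A]$. Then $m<A$ and $|m|\le|A|$, and $m$ is usable by Lemma 1(1). So $m$ does not split $Y$. Since $m\le A$, it agrees with $x$ on $Y$, and so does $b$. Part 2 follows in the same way from a thin state of $[A,b]$. ∎

Call a splitting state $A$ with $|x|<|A|\le q-s$ *admissible* if

- (A1) $x$ is thin in $[x,A]$;
- (A2) some $b\in[x,A]$ has $|b|<|A|$ and $\operatorname{pk}(b,A)\le q$;
- (A3) $A$ has the property in Lemma 7(1).

By Lemma 6, Step 4(a) accepts exactly the admissible candidates.

**Lemma 8.** *Let $A$ be admissible of order $\ell$. Then $\operatorname{pk}(x,A)\le q$. Moreover, there is a set of at most $f$ vertices of $\Delta(x,A)$, called the* sources *of $A$, with the following property. If $z\ge x$ is $e$-closed below some $h\ge A$ and touches all sources, then $z\ge A$.*

*Proof.* By (A2), Lemma 2(2) gives a state $a_1$ of order $\ell-1$ and a vertex $v_1$. By (A3), $a_1$ agrees with $x$ on $Y$. Lemma 4 therefore gives $\operatorname{pk}(x,a)\le|a|+e$ for every $a\in[x,a_1]$. In particular $\operatorname{pk}(x,A)\le q$.

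For $i<f$, apply Lemma 2(2) to $(x,a_i)$ to obtain $a_{i+1}$ and $v_{i+1}$. Then $|a_f|=|x|$. By (A1) and Lemma 2(1), every closed $z\ge x$ lies above $a_f$. If it touches $v_1,\dots,v_f$, it lies successively above $a_{f-1},\dots,a_1$ and $A$. ∎

**Lemma 9.** *If the pivot $A$ is admissible and has order $\ell$, then* Candidates$(\ell)$ *outputs it.*

*Proof.* Some root interval contains $A$. Take a deepest node below this root that contains $A$. All states of its interval split $Y$, and "thin" now refers to this interval.

For all $v,v'\in T$ there is a thin state $B_{v,v'}$ with $B_{v,v'}(v)\ge A(v)$ and $B_{v,v'}(v')\le A(v')$. If $\mu=\ell$, take $A$ itself. If $\mu<\ell$ and there were no such state, these two constraints would define a child containing $A$. The state $\bigvee_v\bigwedge_{v'}B_{v,v'}$, or $C_0$ if $T=\emptyset$, is thin and agrees with $A$ on $T$.

Let $B$ be any thin state that agrees with $A$ on $T$. We claim that
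$$\operatorname{pk}(A,A\vee B)\le\ell+s\qquad\text{and}\qquad\operatorname{pk}(A\wedge B,A)\le\ell+s.\tag{5}$$
By symmetry it suffices to prove the first bound. Put $A_i=A\vee(B\wedge C_i)$. Then $|A_i|\le\ell$ by (1), and $A_N=A\vee B$.

The pair $(A,A_0)$ is a copy of $(A\wedge C_0,C_0)$, to which Lemma 4 applies. Now suppose $A_{i-1}\ne A_i$. By $(\ast)$, the pair $(B\wedge C_{i-1},B\wedge C_i)$ is a copy of window $i$.

- If this window is easy, Lemma 1(2) gives $\operatorname{pk}(A_{i-1},A_i)\le\ell+s$.
- If it is hard, then $(A_{i-1},A_i)$ is a copy of $((A\vee C_{i-1})\wedge C_i,C_i)$. These two states differ only where $A<B$, so they agree on $\operatorname{Marks}(C_i)$. Lemma 4 gives the same bound.

This proves (5).

Since $|A\wedge B|\le\ell$, Lemma 7(1) and (5) give $A\le B$. Lemma 7(2) then gives $|B|\ge\ell$. So $\mu=\ell$, and $A$ is the least thin state that agrees with $A$ on $T$.

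For $v\in T$, let $B_v$ be the least thin state with value at least $A(v)$ at $v$. We have shown that $A=C_0\vee\bigvee_{v\in T}B_v$. Each source is touched by a term of this join. Hence the join $A'\le A$ of $C_0$ and at most $f$ of the states $B_v$ touches all sources. The algorithm outputs $A'$.

Starting from $A'$, make moves of the kind forbidden in Definition 3 until a state that is $e$-closed below $A$ is reached. By Lemma 8 this state is $A$. Thus $\operatorname{pk}(A',A)\le\ell+e=q$, and Lemma 7(1) gives $A'=A$. ∎

**Lemma 10.** *Algorithm 1 meets its specification.*

*Proof.* The results returned in Steps 1, 2 and 4 are valid by Lemmas 6 and 8.

Suppose Step 3 returns $y$. Let $z$ be the maximal result of the first round, and let $z'>z$ be a result of the second. Let $Y$ and $s$ refer to the first round. If $z'\le y{\downarrow}w$ for some $w\in Y$, then by Lemma 6 the first-round result for $w$ lies above $z'$. This contradicts the choice of $z$. So $z'$ agrees with $y$ on $Y$, and Lemma 4 gives $\operatorname{pk}(z',y)\le|x|+s\le q$.

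Now assume $\operatorname{pk}(x,y)\le q$. Replacing $x$ in Step 3 keeps the pair prime and, by Lemma 1(1), preserves this assumption. Suppose the algorithm fails, and let $A$ be the pivot of its last round.

The pivot lies below some $y{\downarrow}w$ and has order at most $q-s$. As Step 2 did not return, Lemma 6 gives $|x|\le|A|\le q-s$. So the algorithm reached Step 4, and all results of Step 2 equal $x$. By Lemma 6, the only $t\in[x,A]$ with $|t|\le|x|$ and $\operatorname{pk}(x,t)\le q$ is $x$. This gives $|A|>|x|$ and, with Lemma 1(1), condition (A1). Condition (A2) holds with $b=x$, and (A3) is Lemma 7(1). Thus $A$ is admissible, and it is a candidate by Lemma 9.

Let $z\ge A$ be $e$-closed below $y$. Apply Lemma 2(3) to $(A,y)$, and then Lemma 7(2) to the resulting state. This shows that $z$ agrees with $y$ on $Y$. Hence $\operatorname{pk}(z,y)\le|z|+s$ by Lemma 4. Since $|y|\le|z|$, we get $z=y$.

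By Lemma 6, every state produced in Step 4(c) is $e$-closed below $y$. So $A$ is not skipped in Step 4(b), and Step 4(c) returns $y$. This contradicts the failure. ∎

### 4.3 Running Time of Algorithm 1

There are $K^{O(g)}$ candidates of order $\ell$, but by (4), Step 4(c) lowers the potential only by $f$. The next lemma closes this gap. It does not assume that $\operatorname{pk}(x,y)\le q$.

**Lemma 11.** *For each $\ell$, Step 4(c) is executed at most $K^{O(f\log K)}$ times.*

*Proof.* Let $\mathcal A$ be the set of admissible states for which the step is executed. Let $z_A\ge A$ be the resulting $e$-closed state, and note that $|z_A|\le K$. If $B$ was treated before $A$, then $A\not\le z_B$ by Step 4(b). By Lemma 8,
$$z_B\text{ misses a source of }A.\tag{6}$$

Call a subfamily *large* if its share is at least the reciprocal of a fixed polynomial in $K$. We shrink $\mathcal A$ to a single state in $O(f\log K)$ steps, passing to a large subfamily each time. This proves the lemma.

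*Cores and items.* We maintain a state $u$ that lies below all members of $\mathcal A$ and differs from $x$ on $Y$. Initially $u=x{\uparrow}w$, for a vertex $w\in Y$ such that a large subfamily lies above this state.

For $A\in\mathcal A$, let $\psi_A(b)$ be the pair consisting of $|b|$ and the number of sources of $A$ touched by $b$. We compare pairs lexicographically. The function $\psi_A$ satisfies the analogue of (1), so it has a greatest minimizer $c_A$ in $[u,A]$. We call $c_A$ the *core* of $A$.

The *inner items* of $A$ are the sources touched by $c_A$, viewed as singletons. Its *outer items* are the components of $H[\Delta(c_A,A)]$. Every source lies in an item. The *weight* of $A$ is $\ell-|c_A|$ plus the number of sources missed by $c_A$. By (A1) it is at most $2f$.

For an outer item $E$, let $c_A+E$ be the core raised to $A$ on $E$. This state has order at least $|c_A|$ and a larger value of $\psi_A$. So each outer item contributes at least one to the weight, and there are at most $2f$ outer items.

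Lowering $A$ to $c_A$ on $E$ gives a state above $u$ of order at most $\ell$. By (A3), its peak to $A$ exceeds $q$. Passing to a copy,
$$\operatorname{pk}(c_A,c_A+E)>|c_A+E|+s.\tag{7}$$

*Columns.* By passing to a large subfamily, we ensure that all members have the same numbers of inner and of outer items. We arrange the items in at most $3f$ *columns*. A column contains one item $E_A$ of each member $A$, and its items are all inner or all outer.

The *height* of a column is the greatest length of a sequence $A_1,\dots,A_p$ in $\mathcal A$ such that $z_{A_j}=0$ on $E_{A_i}$ whenever $j<i$. Heights do not increase when $\mathcal A$ shrinks.

*Claim 1. Every column has small height.*

First consider an inner column. Let $a_i$ be the least thin state of $[u,A_i]$. It minimizes $\psi_{A_i}$ and lies below the core, so it touches the inner items of $A_i$. Put $Z_i=a_1\vee\dots\vee a_i$. Then $a_i\not\le Z_{i-1}$, so $|a_i\wedge Z_{i-1}|>|a_i|$. By (1), $|Z_i|<|Z_{i-1}|$. Hence $p\le K+1$.

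For an outer column, put $Z_i=c_{A_1}\vee\dots\vee c_{A_i}$. Every $b\in[Z_{i-1},Z_i]$ satisfies
$$|b|=|Z_i|+|b\wedge c_{A_i}|-|c_{A_i}|\ge|Z_i|.$$
So $Z_i$ is thin in this interval, and in particular $|Z_i|\le K$.

The items $E_{A_i}$ are disjoint, since $z_{A_j}$ touches all of $E_{A_j}$. Also $Z_{i-1}=0$ on $E_{A_i}$. Therefore $(Z_i,Z_i\vee(c_{A_i}+E_{A_i}))$ is a copy of the pair in (7), and so it is a hard bump. Lemma 5 bounds $p$, which proves Claim 1.

*Claim 2. If $|\mathcal A|\ge2$, then some column satisfies one of the following.*

- (i) It is outer, and some vertex lies in $E_A$ for all $A$ in a large subfamily.
- (ii) There are large subfamilies $\mathcal A_1,\mathcal A_2$ such that $z_B=0$ on $E_A$ for all $B\in\mathcal A_1$ and $A\in\mathcal A_2$.

Let $N=|\mathcal A|$ and $\varepsilon=1/(12f)$. By (6), in some column there are at least $\varepsilon N^2$ pairs $(A,B)$ such that $z_B$ misses a vertex of $E_A$. We consider only these pairs.

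We select a small number of states of the guide, including the first and the last. Consecutive selected states $P\le P'$ define a *layer* $\{v:P(v)=0,\ P'(v)=2\}$. We arrange that each layer contains the items of at most $\varepsilon N/(4K)$ members. To do so, scan the guide, and whenever this bound is first exceeded, select the current state and its predecessor.

Let $S$ consist of $M$ and the held sets of the selected states. Every component $D$ of $H[U\setminus S]$ lies in a layer and has $N(D)\subseteq S$.

Suppose $E_A$ meets $S$ in at least $\varepsilon N^2/4$ pairs. Then one vertex $v\in S$ lies in $E_A$ in at least $\varepsilon N^2/(4|S|)$ pairs. For an outer column this gives (i). For an inner column it gives (ii), where $\mathcal A_1$ consists of the $B$ for which $z_B$ misses $v$, and $\mathcal A_2$ of the $A$ with $E_A=\{v\}$.

Otherwise discard these pairs. Discard also the at most $\varepsilon N^2/4$ pairs in which $z_B$ holds a vertex of the layer containing $E_A$. At least $\varepsilon N^2/2$ pairs remain. For each of them, $z_B=0$ on the component $D$ that contains $E_A$.

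Let the *anchors* be the vertices of $S$, together with one vertex from each component that meets a path of the guide. There is a small number of anchors, because deleting $S$ cuts the paths into a small number of pieces.

For each remaining pair, $z_B$ misses an anchor in $N[D]$. Otherwise $z_B$ holds all of $N(D)$, and $D$ meets no path. The guide then raises $D$ from $0$ to $2$ while holding at most $s\le e$ of its vertices. This contradicts that $z_B$ is $e$-closed.

So one layer and one anchor serve a $K^{-O(1)}$ share of all $N^2$ pairs. Let $\mathcal A_1$ consist of the $B$ such that $z_B$ holds no vertex of this layer and misses this anchor. Let $\mathcal A_2$ consist of the $A$ whose item lies in a component $D$ of this layer with the anchor in $N[D]$. These subfamilies satisfy (ii), which proves Claim 2.

*Shrinking the family.* In case (ii), a sequence for $\mathcal A_1$ followed by a sequence for $\mathcal A_2$ is a sequence for $\mathcal A$. So in one of the two subfamilies the column has at most half its former height. We pass to that subfamily. By Claim 1, this happens $O(\log K)$ times for each column.

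In case (i), let $v$ be the common vertex. Pass to a large subfamily whose members have $v\in E_A$ and the same value at $v$. Replace $u$ by the least state above it with that value at $v$.

Fix a member $A$, with old core $c$, new core $c'$, and $E=E_A$. We have $\psi_A(c\wedge c')\ge\psi_A(c)$, hence $\psi_A(c\vee c')\le\psi_A(c')$, and so $c\le c'$.

Let $c_1$ equal $c'$ on $E$ and $c$ elsewhere. Let $c_2$ equal $c$ on $E$ and $c'$ elsewhere. The state $c_1=c'\wedge(c+E)$ lies above the new $u$, so $\psi_A(c_1)\ge\psi_A(c')$. Therefore $\psi_A(c_2)\le\psi_A(c)$, which forces $c_2=c$.

Thus the core changes only inside $E$, and all other items stay as they are. Since $c'>c$, the weight drops by at least one. We delete the column of $E$, pass to a large subfamily with equal numbers of new items of each kind, and create columns for them.

Case (i) therefore occurs at most $2f$ times. At most $3f$ columns exist at the end and at most $2f$ were deleted, so case (ii) occurs $O(f\log K)$ times. ∎

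**Lemma 12.** *Algorithm 1 runs in time $2^{O(k\log^2k)}\cdot n^{O(1)}$.*

*Proof.* In both kinds of search tree, a node has a small number of children and $\mu$ increases along every edge. Since $\mu\ge|y|$ and $f\le g$, there are $K^{O(g)}$ candidates of order $\ell$. Apart from its recursive calls, Descend therefore takes time $K^{O(K)}n^{O(1)}$.

Step 2 runs Explore a small number of times. For each $\ell$, Step 4(a) runs it $K^{O(g)}$ times. By Lemma 11, Step 4(c) runs it $K^{O(f\log K)}$ times.

Together with (4), this gives a number $\gamma=K^{O(\log K)}$ with the following property: for each $j\ge1$, at most $\gamma^j$ nodes of Explore make calls of potential $\Phi-j$. The calls made at one node have total length at most $\operatorname{len}(x,y)$.

By induction, the total number of calls of Descend is at most $(2\gamma)^\Phi\operatorname{len}(x,y)$, because
$$1+\sum_{j=1}^{\Phi}\gamma^j(2\gamma)^{\Phi-j}\le(2\gamma)^\Phi.$$
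Finally, $\Phi\le2K$ and $\operatorname{len}(x,y)\le2n$. ∎

**Theorem 1.** *Let $H$ be a host as in Section 3, let $a\le b$ be states of $H$, and let $q\le K$. In time $2^{O(k\log^2k)}\cdot n^{O(1)}$ one can find a sweep from $a$ to $b$ of peak at most $q$, or determine that there is none.*

*Proof.* We first decide whether $\operatorname{pk}(a,b)\le q$. We may assume $|a|,|b|\le q$. By Lemma 1(1) we may split at a thin state, and by symmetry we may then assume that $b$ is thin in $[a,b]$.

While $a\ne b$, let $y$ be minimal among the thin states of $[a,b]$ other than $a$. The pair $(a,y)$ is prime, and we call Descend$(a,y,q)$. If the call fails, then $\operatorname{pk}(a,b)\ge\operatorname{pk}(a,y)>q$. If it returns $z$, we replace $a$ by the greatest thin state of $[a,z]$. This state is larger than $a$, and by Lemma 1(1) the replacement does not change the answer. So at most $2n$ calls are needed.

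To construct a sweep, repeatedly try all moves from the current state and keep one after which the answer is still positive. This takes $O(n^2)$ decisions. ∎

## 5 Computing Pathwidth

It remains to supply the path decomposition and the tables. For the decomposition we use iterative compression [19].

**Theorem 2.** *There is a deterministic algorithm that, given an $n$-vertex graph $G$ and an integer $k$, runs in time $2^{O(k\log^2k)}\cdot n^{O(1)}$ and either outputs a path decomposition of width at most $k$ or correctly reports that $\mathbf{pw}(G)>k$.*

*Proof.* Suppose first that a decomposition of width at most $k+1$ with $O(n)$ bags is known. There are $O(n^3)$ blocks, and each table has $2^{O(k)}$ entries. We process the blocks $D_0$ in order of increasing size. When $D_0$ is reached, $G[N[D_0]]$ is a host, so Theorem 1 with $q=0,\dots,K$ gives its table.

Afterwards $G$ itself is a host. We apply Theorem 1 to the constant states $0$ and $2$ with $q=k+1$.

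In general, we add the vertices of $G$ one at a time. Putting the new vertex into every bag of the previous decomposition gives width at most $k+1$, and we run the procedure above. If it reports that the current subgraph has pathwidth greater than $k$, then so does $G$. ∎

## 6 Conclusions and Further Research

Pathwidth can be computed exactly with an exponent within a factor $O(\log^2k)$ of linear. The same holds for the vertex separation number, the node search number and the interval thickness.

We have not reached single-exponential time. One logarithmic factor is lost only in the halving step of Lemma 11. A bound of $K^{O(f)}$ there would give running time $2^{O(k\log k)}\cdot n^{O(1)}$. We also do not know whether the new dependence on $k$ can be combined with a linear dependence on $n$.

Finally, our argument depends on solutions being chains in a lattice on which the order satisfies (1). It does not improve the bound of [20] for treedepth. Cutwidth has a similar lattice with a submodular order function, and is a natural next case.

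## References

1. N. Alon, J. Pach, R. Pinchasi, R. Radoičić, M. Sharir. Crossing patterns of semi-algebraic sets. *J. Combin. Theory Ser. A* 111, 2005.
2. A. Anand. Greedy region growing: Improved approximations for cutwidth, pathwidth, flow-expander decomposition, and more. arXiv:2610.17237, 2026.
3. S. Arnborg, D. G. Corneil, A. Proskurowski. Complexity of finding embeddings in a $k$-tree. *SIAM J. Algebraic Discrete Methods* 8, 1987.
4. D. Bienstock, P. Seymour. Monotonicity in graph searching. *J. Algorithms* 12, 1991.
5. H. L. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. *SIAM J. Comput.* 25, 1996.
6. H. L. Bodlaender, T. Kloks. Efficient and constructive algorithms for the pathwidth and treewidth of graphs. *J. Algorithms* 21, 1996. Preliminary version in ICALP 1991.
7. É. Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558, 2026.
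8. J. Chen, Y. Liu, S. Lu. An improved parameterized algorithm for the minimum node multiway cut problem. *Algorithmica* 55, 2009.
9. J. A. Ellis, I. H. Sudborough, J. S. Turner. The vertex separation and search number of a graph. *Inform. and Comput.* 113, 1994.
10. M. Fürer. Faster computation of path-width. IWOCA 2016.
11. J. Gustedt. On the pathwidth of chordal graphs. *Discrete Appl. Math.* 45, 1993.
12. E. J. Kim, S. Kratsch, M. Pilipczuk, M. Wahlström. Flow-augmentation II: Undirected graphs. arXiv:2007.09018.
13. N. G. Kinnersley. The vertex separation number of a graph equals its path-width. *Inform. Process. Lett.* 42, 1992.
14. L. M. Kirousis, C. H. Papadimitriou. Interval graphs and searching. *Discrete Math.* 55, 1985.
15. T. Korhonen, D. Lokshtanov. An improved parameterized algorithm for treewidth. STOC 2023. arXiv:2211.07154.
16. J. Lagergren, S. Arnborg. Finding minimal forbidden minors using a finite congruence. ICALP 1991.
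17. D. Marx. Parameterized graph separation problems. *Theoret. Comput. Sci.* 351, 2006.
18. D. Marx, B. O'Sullivan, I. Razgon. Finding small separators in linear time via treewidth reduction. *ACM Trans. Algorithms* 9, 2013.
19. B. Reed, K. Smith, A. Vetta. Finding odd cycle transversals. *Oper. Res. Lett.* 32, 2004.
20. F. Reidl, P. Rossmanith, F. Sánchez Villaamil, S. Sikdar. A faster parameterized algorithm for treedepth. ICALP 2014. arXiv:1401.7540.
21. N. Robertson, P. D. Seymour. Graph minors I: Excluding a forest. *J. Combin. Theory Ser. B* 35, 1983.
22. H. Tamaki. A polynomial time algorithm for bounded directed pathwidth. WG 2011.
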